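# Performance Bounds for Richardson–Lucy Reconstruction Under Poisson Noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** Photon-limited images are routinely reconstructed by the Richardson–Lucy iteration, also called ML-EM. It starts from a flat image, uses no penalty, and is stopped early. Existing risk bounds for positivity- and flux-preserving systems concern other estimators. They do not transfer, because the iteration is nonlinear, starts far from the truth, and must be halted before it reaches the optimum it is seeking. We prove that the unmodified iteration attains minimax rates. The basis is an oracle inequality for any system with a sufficiently regular response. For a blur of order $a>d$ in dimension $d$, a positive image of Sobolev smoothness $\beta$, and $I$ expected photons, the risk is of order $I^{-2\beta/(2\beta+2a+d)}$. This holds for every $\beta>0$, with no logarithmic loss. We also obtain optimal rates for Gaussian blur, finite detector arrays and emission tomography with detector blur, together with a stopping rule that does not use $\beta$.

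## I. Introduction

A photon-counting instrument observes

$$y\sim \mathrm{Poisson}(I\,Af^*),\tag{1}$$

where $f^*$ is the image, normalized to unit mass, and $I$ is the total intensity. Raginsky, Willett, Harmany and Marcia [1] stressed that performance bounds for (1) must respect two physical properties of $A$:

- **Positivity:** $A$ maps nonnegative images to nonnegative intensities.
- **Flux preservation:** $A$ cannot create light.

They proved an oracle inequality for a penalized likelihood estimator, defined as a global minimizer over a countable set. Their reconstructions, however, came from an iterative solver.

This gap between the estimator that is analyzed and the algorithm that is run is widest for the standard method of the field. When the columns of $A$ sum to one, the iteration of Richardson [2] and Lucy [3], which is the EM algorithm of Shepp and Vardi [4], reads

$$f_0=\text{constant},\qquad f_{t+1}\ \propto\ f_t\cdot A^*\!\left(\frac{y}{Af_t}\right).\tag{2}$$

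It has been used for decades in astronomy, microscopy and nuclear medicine. Its iterates first improve and then break up into spikes, so users stop it early. We determine how accurate the stopped iterate is.

### A. Main result

We establish:

- a description of (2) as a perturbed gradient descent on the error of the image;
- an oracle inequality that needs neither a restricted isometry property nor a good starting point;
- matching upper and lower risk bounds for the standard models of blur; and
- a data-driven stopping rule with the same rate.

In particular, for a blur of order $a>d$ and any smoothness $\beta>0$,

$$\text{risk after } T\asymp I^{\frac{2a}{2\beta+2a+d}}\text{ iterations}\ \asymp\ \text{minimax risk}\ \asymp\ I^{-\frac{2\beta}{2\beta+2a+d}}.$$

On these classes, no penalty, sieve or post-filter can improve the worst-case risk by more than a constant factor.

The reason is as follows. To first order, each step adds a backprojected residual to $\log f_t$. The remainder is nonlinear and need not be small. But it is smooth and quadratic in the residual, and the squared residuals are summable. The nonlinearity therefore traces a path of bounded length among smooth functions, and the first-order dynamics corrects for such a path as efficiently as it recovers one smooth image.

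### B. Relation to previous performance bounds

The analysis of [1] was sharpened for sparse signals and near-isometric matrices in [5], [6]. For smoothing operators, minimax rates are classical and are attained by kernel, series and wavelet estimators [7]–[9]. They are also attained by linear iterations such as Landweber's [10]. Our lower bounds use the standard arguments of that literature. The contribution here is the upper bounds for (2).

For (2) itself, Csiszár and Tusnády [11] proved convergence of the likelihood. Resmerita, Engl and Iusem [12] obtained weak convergence and regularization results under additional assumptions on the iterates. Munk and Pricop [13] studied self-regularization in a simplified noise model, and Pouchol and Verdier [14] explained the spiky limits. Barrett, Wilson and Tsui [15] derived a formal linearization of the noise. To our knowledge, no optimal rate for the image error of (2) was known.

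Rates are known for entropic variants of Landweber's method with a least-squares fit [16], [17]. Those algorithms are exactly gradient descent in a dual variable, and we borrow that viewpoint. We also use the idea of tracking a moving comparator from Zinkevich [18], and a sampling argument of Bach [19].

### C. Organization of the paper

Section II formulates the problem and describes the structure of the iterates. Section III gives the oracle inequality, the rates and the stopping rule. Section IV has examples. All proofs are in the appendices.

## II. Problem formulation and approach

### A. The imaging system

The field of view $X$ is the torus $\mathbb T^d$ or the closure of a bounded smooth domain in $\mathbb R^d$. Images are densities with respect to the uniform probability measure $\mu$ on $X$. We write $\|\cdot\|_\sigma$ for the norm of the Sobolev space $H^\sigma(X)$.

A photon emitted at $x$ is recorded at a point $y$ of a finite or continuous detector space, with law $k(x,y)\nu(dy)$. Thus $k\ge0$ and $\int k(x,y)\nu(dy)=1$. Put

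$$Af(y)=\int k(x,y)f(x)\,\mu(dx),\qquad A^*w(x)=\int k(x,y)w(y)\,\nu(dy).$$

We take $\nu$ to be the response to the flat image, so that $A1=1$. Throughout, we assume that for some $s>d/2$ and $c>0$,

$$\sup_y\|k(\cdot,y)\|_s\le M,\qquad Af^*\ge c,\qquad \int f^*\log f^*\,d\mu\le \bar D.\tag{3}$$

The middle condition is the analogue of the positivity condition in [1]. We impose it only on the true image. Constants, including those hidden in $\lesssim$, may depend on the system and on the fixed parameters of each statement. They never depend on the number of photons or iterations.

### B. Reconstruction and risk

Given the photon count $n\sim\mathrm{Poisson}(I)$, the recorded positions $Y_1,\dots,Y_n$ are i.i.d. with law $P=(Af^*)\nu$. Iteration (2) is

$$f_0=1,\qquad f_{t+1}(x)=f_t(x)\,\frac1n\sum_{i=1}^n\frac{k(x,Y_i)}{Af_t(Y_i)},\tag{4}$$

with $f_t=1$ if $n=0$. Every $f_t$ is a probability density. The *noiseless iteration* replaces the empirical measure $P_n$ in (4) by $P$.

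We measure error by the squared Hellinger distance, which is dominated by the Kullback–Leibler divergence:

$$R(f^*,f)=\int\big(\sqrt f-\sqrt{f^*}\big)^2d\mu\ \le\ D(f^*\|f)=\int\Big(f^*\log\frac{f^*}{f}-f^*+f\Big)d\mu .$$

For densities, $\tfrac14\|f-f^*\|_{L^1}^2\le R(f^*,f)\le2$.

### C. Structure of the iterates

Define

$$\kappa_y=\frac{k(\cdot,y)}{Af^*(y)},\qquad A_n^*w=\frac1n\sum_{i}w_i\kappa_{Y_i},\qquad \xi=A_n^*1-1,\qquad b_t=\frac{Af_t}{Af^*}-1 .$$

Here $\xi$ is the backprojected photon noise and $b_t$ is the relative error at the detectors. We give $\mathbb R^n$ the inner product $\langle w,w'\rangle_n=n^{-1}\sum_i w_iw_i'$, with norm $|\cdot|_n$, and evaluate functions of $y$ at the $Y_i$. Writing $\langle\cdot,\cdot\rangle$ for integration against $\mu$, we have

$$\langle A_n^*w,f_t-f^*\rangle=\langle w,b_t\rangle_n,\qquad \langle\xi,f_t-f^*\rangle=P_nb_t.\tag{5}$$

**Theorem 1.** *Let $D_t=D(f^*\|f_t)$. Given $n$, the following holds for all $t$ with probability at least $1-C/n$:*

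$$\log f_t=A_n^*w_t+t\xi+q_t,\qquad w_{t+1}=w_t-b_t,\qquad w_0=0,\quad q_0=0,\tag{6}$$

$$\|q_{t+1}-q_t\|_s\le C\big(|b_t|_n^2+\|\xi\|_s^2\big),\tag{7}$$

$$D_{t+1}+C^{-1}|b_t|_n^2\le D_t+\langle\xi,f_t-f^*\rangle+C\|\xi\|_s^2.\tag{8}$$

*The noiseless iteration satisfies the same statements with $\xi=0$.*

By (5), $b_t$ is the gradient at $w_t$ of the convex function $w\mapsto D(f^*\|e^{A_n^*w+t\xi+q_t})$. So (6) is gradient descent on the image error, with a moving offset. Without noise, (7) and (8) give $\sum_t\|q_{t+1}-q_t\|_s\lesssim1$.

### D. Summary of notation

- $I$, $n$: expected and observed photon counts
- $T$: number of iterations
- $s$: regularity of the response in (3)
- $a$, $\beta$: order of the blur and smoothness of the image
- $\xi$, $b_t$, $q_t$: noise, detector error and nonlinear drift
- $\|w\|$: norm in $L^2(\nu)$, equivalent by (3) to the norm in $L^2(P)$

## III. Bounds on the expected risk

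### A. An oracle inequality

The oracle fits $f^*$ by the exponential of a backprojection and pays a penalty that decreases with $T$:

$$R_T^*=\inf_w\Big\{D\big(f^*\|e^{A^*w}\big)+\frac{\|w\|^2}{T}\Big\}.$$

Fix $L\ge1$. The corresponding quadratic cost of a function $\varphi$ on $X$ is

$$\mathcal E_T(\varphi)=\inf\Big\{\int(\varphi-A^*w)^2f^*d\mu+\frac{\|w\|^2}{T}\ :\ \|\varphi-A^*w\|_\infty\le L\Big\}.$$

**Theorem 2.** *Assume (3). Given $n\ge2$ and $1\le T\le n/\log n$,*

$$\mathbb E\,R(f^*,f_T)\lesssim R_T^*+\sup_{\|q\|_s\le1}\mathcal E_T(q)+\mathbb E\min\{1,\mathcal E_T(T\xi)\}+\frac1T+\frac Tn.\tag{9}$$

*Remark 1.* No term on the right involves the iterates. The first is a bias and the third is a variance. The second is the price of the nonlinearity: it is the bias of an image as smooth as the response of the instrument.

**Corollary 1.** *Assume (3), and suppose $A$ is injective on finite signed measures. Then $\mathbb E\,R(f^*,f_T)\to0$ whenever $T\to\infty$ and $T^2/I\to0$. The noiseless iteration satisfies $D(f^*\|f_t)\to0$, and so converges to $f^*$ in $L^1$.*

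*Remark 2.* In both results, $f^*$ may be discontinuous or unbounded, and it may vanish on open sets.

### B. Risk bounds for smooth images

For $\beta>0$ and $\Lambda>1$, let $\mathcal F_\beta$ be the set of densities with $\Lambda^{-1}\le f\le\Lambda$ and $\|f-1\|_\beta\le\Lambda$. Put

$$\mathcal R(T)=\sup_{f^*\in\mathcal F_\beta}\mathbb E\,R(f^*,f_T),\qquad \mathcal R_{\min}=\inf_{\hat f}\sup_{f^*\in\mathcal F_\beta}\mathbb E\,R(f^*,\hat f),$$

where the infimum is over all estimators.

A system *has order $a$* if $A^*$ maps $L^2(\nu)$ boundedly onto $H^a(X)$. By (3), this forces $a\ge s$. A *convolution system* has $k(x,y)=k(y-x)$ on $\mathbb T^d$. Set

$$T_\beta=\big\lceil I^{\frac{2a}{2\beta+2a+d}}\big\rceil,\qquad r_\beta=I^{-\frac{2\beta}{2\beta+2a+d}}.$$

**Theorem 3.** *For all sufficiently large $I$, the following hold.*

*(a) For a system of order $a$ and $0<\beta\le s$,*
$$\mathcal R(T_\beta)\asymp\mathcal R_{\min}\asymp r_\beta.$$

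*(b) For a convolution system with $|\hat k(\omega)|\asymp(1+|\omega|)^{-a}$ and $a>d$, the same conclusion holds for every $\beta>0$.*

*(c) Suppose the output of the system in (b) is collected by $N$ equal cubical detectors, and $d/2<\beta<a-d/2$. With $T=\min\{T_\beta,\lceil N^{2a/d}\rceil\}$, uniformly in $N$,*
$$\mathcal R(T)\asymp\mathcal R_{\min}\asymp r_\beta+N^{-2\beta/d}.$$

*(d) For a convolution system with $e^{-c_1|\omega|^\gamma}\lesssim|\hat k(\omega)|\lesssim e^{-c_2|\omega|^\gamma}$, where $c_1,c_2,\gamma>0$, and every $\beta>0$,*
$$\mathcal R(\lceil I^{1/3}\rceil)\asymp\mathcal R_{\min}\asymp(\log I)^{-2\beta/\gamma}.$$

We note three consequences.

1) Images with edges are covered, since piecewise smooth images lie in $H^\beta$ for $\beta<1/2$.

2) By (b), the iteration does not saturate. It exploits all the smoothness of the image, even when the image is much smoother than the blur.

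3) As in [1], the bound in (c) has one term governed by photons and one by detectors. Here the photon term does not grow with $N$, even when most detectors record nothing. The detector term cannot be improved on $\mathcal F_\beta$ by any sensing matrix with $N$ rows.

### C. Choosing the number of iterations

Split the photons into two groups by fair coin tosses. Run (4) on the first group, and let $P'$ be the empirical measure of the second. Choose

$$\hat T\in\arg\min_{1\le t\le I}\Big\{\|Af_t\|^2-2P'(Af_t)+\frac{t^{d/2a}}{I}\Big\}.$$

This is a penalized form of cross-validation, which Coakley [20] proposed for stopping EM. It uses neither $\beta$ nor $\Lambda$.

**Theorem 4.** *In cases (a) and (b) of Theorem 3, $R(f^*,f_{\hat T})=O_{\mathbb P}(r_\beta)$ as $I\to\infty$, uniformly over $\mathcal F_\beta$.*

## IV. Examples

*Deblurring.* Part (b) covers the periodized Laplace kernel for $d=1$, where $a=2$, and Matérn kernels of order $a>d$. Part (d) covers Gaussian and Lorentzian blur. Part (a) allows the blur to vary across the field.

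*Emission tomography.* Let $X$ be the unit disk. Each photon yields a uniform direction $\theta$ and an offset $\tau=x\cdot\theta+Z$, where the detector blur $Z$ has Laplace density $\psi$ with scale $h$. The density of $\nu$ is comparable to $\psi(\tau)$, and the first condition in (3) holds for $1<s<3/2$.

The function $A^*w$ is the backprojection of $F(\theta,u)=\int\psi(\tau-u)w(\theta,\tau)\,d\tau$. Since $F-h^2\partial_u^2F=w$, the map $w\mapsto F$ is bounded and onto $L^2(S^1;H^2[-1,1])$. Backprojection maps this space boundedly onto $H^{5/2}(X)$, by duality with the two-sided half-derivative estimate for the Radon transform [21, Thm. II.5.1]. Hence $a=5/2$, and ML-EM attains the minimax rate $I^{-2\beta/(2\beta+7)}$ for $0<\beta<3/2$.

## V. Conclusions

Early stopping alone makes the Richardson–Lucy iteration rate-optimal, from a flat start and under exact Poisson noise. The analysis has limits. It requires a bounded response, which excludes the unblurred Radon transform. The sharp rates concern Sobolev images bounded away from zero, and we make no such claim for sparse images or random compressive matrices. The constants have not been optimized.

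## Appendix A. Proof of Theorem 1

The standard facts (F1)–(F3) used below are stated in Appendix F.

**The event.** The embedding $H^s\subset C(X)$ is compact. So the detector space splits into finitely many cells on which $\|k(\cdot,y)-k(\cdot,y')\|_\infty\le c/4$. Discard the null cells, and let $p$ be the least $\nu$-mass of a remaining cell.

Since $\|\kappa_y\|_s\le M/c$ and $\mathbb E\kappa_Y=1$, we have $\mathbb E\|\xi\|_s^2\lesssim1/n$. By Chebyshev's inequality, with probability $1-C/n$ every cell has $P_n$-mass at least $cp/2$, and

$$\|\xi\|_s\le1,\qquad\|\xi\|_\infty\le cp/25\le1/2.$$

We work on this event.

**Likelihood inequalities.** This step follows [11]. Let $m_t=A_n^*\big(1/(1+b_t)\big)$, so that $f_{t+1}=m_tf_t$. The function $f^\dagger=f^*(1+\xi)$ is a density, because $\langle\kappa_y,f^*\rangle=1$. Jensen's inequality gives

$$(1+\xi)\log\frac{m_t}{1+\xi}\ge-A_n^*\log(1+b_t).$$

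Integrating against $f^*$ and using $D(f^\dagger\|f^*)\ge0$, we obtain

$$\langle f^\dagger,\log m_t\rangle\ge-P_n\log(1+b_t).\tag{10}$$

The right side is nonincreasing in $t$, since EM increases the likelihood. The left sides for times $0,\dots,t-1$ sum to $\langle f^\dagger,\log f_t\rangle\le\langle f^\dagger,\log f^\dagger\rangle\lesssim1$. Together with (5) and $\langle\xi,f^*\rangle=0$, this gives

$$P_n\big[b_t-\log(1+b_t)\big]\le C/t+cp/25.\tag{11}$$

**Two-sided bounds on $1+b_t$.** We have $1+b_t(y)=\langle\kappa_y,f_t\rangle\le M_1$, where $M_1=\sup_y\|\kappa_y\|_\infty$. Hence $m_t\ge1/(2M_1)$ and $Af_t\ge(2M_1)^{-t}$.

Suppose $Af_t<c/4$ at a point of some cell. Then $b_t\le-1/2$ on that cell, so the left side of (11) exceeds $cp/11$. This forces $t\lesssim1$. Therefore

$$1+b_t\asymp1\quad\text{on every cell, uniformly in }t.\tag{12}$$

**The expansion.** Let $\chi(b)=b^2/(1+b)$. Then

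$$h_t:=m_t-1=\xi-A_n^*b_t+A_n^*\chi(b_t).$$

By (12), $\|A_n^*\chi(b_t)\|_s\lesssim|b_t|_n^2$ and $\|h_t\|_s\lesssim\|\xi\|_s+|b_t|_n\lesssim1$. Since $m_t$ is bounded below, (F1) gives $\|\log(1+h_t)-h_t\|_s\lesssim\|h_t\|_s^2$. Thus (6) and (7) hold with

$$q_{t+1}-q_t=\log(1+h_t)-h_t+A_n^*\chi(b_t).$$

Finally, $D_{t+1}=D_t-\langle f^\dagger,\log m_t\rangle+\langle f^*\xi,\log m_t\rangle$. By (10) and (12), this is at most

$$D_t+P_nb_t-C^{-1}|b_t|_n^2+C\|\xi\|_s\big(\|\xi\|_s+|b_t|_n\big).$$

Young's inequality and (5) give (8). The noiseless proof is identical. ∎

## Appendix B. Proofs of Theorem 2 and Corollary 1

**Step 1: passing from $A^*$ to $A_n^*$.** On $H^s$, let $\Sigma=\mathbb E\,\kappa_Y\otimes\kappa_Y$, and let $\Sigma_n$ be its empirical version. For $\lambda=C\log n/n$ with $C$ large, we claim that with probability $1-O(1/n)$,

$$-\tfrac12(\Sigma+\lambda)\preceq\Sigma_n-\Sigma\preceq\tfrac12(\Sigma+\lambda).\tag{13}$$

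Indeed, the operator $Z=(\Sigma+\lambda)^{-1/2}(\kappa_Y\otimes\kappa_Y-\Sigma)(\Sigma+\lambda)^{-1/2}$ satisfies

$$\|Z\|\le U,\qquad\|\mathbb EZ^2\|\le U,\qquad\operatorname{tr}\mathbb EZ^2\le U^2,\qquad U=M^2/(c^2\lambda).$$

Apply (F3) to $\pm Z$ with $u=3\log n$. To pass to infinite dimension, do this for the projections of $\kappa_Y$ onto increasing finite-dimensional subspaces. The resulting events decrease to (13).

Since $A^*w=\mathbb E[w(Y)\kappa_Y]$, (13) implies that for all $\varphi\in H^s$,

$$\langle A^*w,\varphi\rangle_{H^s}\lesssim\|w\|\Big(\langle\varphi,\Sigma_n\varphi\rangle_{H^s}^{1/2}+\sqrt\lambda\,\|\varphi\|_s\Big).$$

The bracket is the support function of the closed convex set $\{A_n^*\tilde w+e:|\tilde w|_n\le1,\ \|e\|_s\le\sqrt\lambda\}$. As $\lambda\lesssim1/T$, every $w$ therefore has a counterpart $\tilde w\in\mathbb R^n$ with

$$|\tilde w|_n\lesssim\|w\|,\qquad\|A^*w-A_n^*\tilde w\|_s\lesssim\|w\|/\sqrt T.\tag{14}$$

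Work on (13) and on the event of Theorem 1, and put

$$\varepsilon=R_T^*+\sup_{\|q\|_s\le1}\mathcal E_T(q)+\mathcal E_T(T\xi)+\frac1T+T\|\xi\|_s^2.$$

Since $R\le2$, it suffices to prove $D_T\lesssim\varepsilon$ when $\varepsilon\le1$.

Call a function $\Delta$ *small* if $\|\Delta\|_\infty\lesssim1$ and $\int\Delta^2f^*d\mu\lesssim\varepsilon$. By (14), both $T\xi$ and every unit vector of $H^s$ can be written as

$$A_n^*w+\Delta,\qquad|w|_n^2\lesssim T\varepsilon,\quad\Delta\text{ small}.\tag{15}$$

For small $\Delta$ and any integrable $f\ge0$, the identity $f-f^*=(\sqrt f-\sqrt{f^*})^2+2\sqrt{f^*}(\sqrt f-\sqrt{f^*})$ gives

$$|\langle\Delta,f-f^*\rangle|\lesssim D(f^*\|f)+\varepsilon.\tag{16}$$

**Step 2: the drift has bounded length.** Write $T\xi=A_n^*\zeta+\Delta$ as in (15). By (5) and (16),

$$\langle\xi,f_t-f^*\rangle\lesssim\sqrt{\varepsilon/T}\,|b_t|_n+(D_t+\varepsilon)/T.$$

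Substituting in (8) gives $D_{t+1}+C^{-1}|b_t|_n^2\le(1+C/T)D_t+C\varepsilon/T$. Hence

$$D_t+\sum_{r\le j<t}|b_j|_n^2\lesssim D_r+\varepsilon\qquad(0\le r\le t\le T).\tag{17}$$

Taking $r=0$ and using (7), we get

$$\sum_{t<T}|b_t|_n^2\lesssim1,\qquad\sum_{t<T}\|q_{t+1}-q_t\|_s\lesssim1.\tag{18}$$

**Step 3: a moving comparator.** Choose $w^0$ with $D(f^*\|e^{A^*w^0})+\|w^0\|^2/T\le\varepsilon$, and let $\tilde w^0$ be its counterpart in (14). Decompose each increment as $q_{t+1}-q_t=A_n^*\zeta_t+\Delta_t'$, using (15) scaled by the norm of that increment. Define

$$w_t'=\tilde w^0-\frac tT\zeta-\sum_{r<t}\zeta_r.$$

By (18),

$$W:=|w_0'|_n+\sum_{t<T}|w_{t+1}'-w_t'|_n\lesssim\sqrt{T\varepsilon}.$$

Also by (18), $A_n^*w_t'+t\xi+q_t=A^*w^0+\Delta_t$, where $\Delta_t$ is small uniformly in $t\le T$.

Let $\Phi(u)=D(f^*\|e^u)$. Then

$$\Phi(u+\Delta)=\Phi(u)+\langle e^\Delta-1,e^u-f^*\rangle+\langle e^\Delta-1-\Delta,f^*\rangle.$$

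If $\Delta$ is small, so is $e^\Delta-1$. Hence (16) gives $\Phi(A^*w^0+\Delta_t)\lesssim\varepsilon$. Convexity of $\Phi$, with (5) and (6), now yields

$$D_t\le C\varepsilon+\langle b_t,w_t-w_t'\rangle_n.\tag{19}$$

**Step 4: summation.** Let $V=\max_{t\le T}|w_t|_n$. Since $b_t=w_t-w_{t+1}$, for every $\tau\le T$ we have

$$\sum_{t<\tau}\langle b_t,w_t\rangle_n=\tfrac12\sum_{t<\tau}|b_t|_n^2-\tfrac12|w_\tau|_n^2,\qquad-\sum_{t<\tau}\langle b_t,w_t'\rangle_n\le2WV.$$

The second bound is summation by parts. Using (18), (19) and $T\varepsilon\ge1$, we obtain

$$\sum_{t<\tau}D_t+\tfrac12|w_\tau|_n^2\le CT\varepsilon+2WV.$$

Choosing $\tau$ to attain $V$ gives $V^2\lesssim T\varepsilon$. Choosing $\tau=T$ then gives $\sum_{t<T}D_t\lesssim T\varepsilon$. So $D_r\lesssim\varepsilon$ for some $r\le T/2$. By (17) and (18),

$$D_T\lesssim\varepsilon,\qquad|w_T|_n^2\lesssim T\varepsilon,\qquad\|q_T\|_s\lesssim1.\tag{20}$$

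This proves Theorem 2. For later use, (17) and (19) also give, when $T\ge2$,

$$\min_{1\le t\le T}|b_t|_n^2\lesssim\varepsilon/T,\qquad D_t\lesssim\varepsilon+T|b_t|_n^2\quad(t\le T).\tag{21}$$

For the noiseless iteration, (13) and (14) are unnecessary, and (20) holds for every $T$ with $\varepsilon\le1$. ∎

**Proof of Corollary 1.** By injectivity and the Hahn–Banach theorem, the range of $A^*$ is dense in $C(X)$. The unit ball of $H^s$ is precompact there, so the second term of (9) tends to zero.

Truncate $\log f^*$ and approximate the truncation by uniformly bounded continuous functions. This shows that $\inf_{u\in C(X)}\Phi(u)=0$, so $R_T^*\to0$. Taking $w=0$ bounds the third term of (9) by $CT^2/n$. The claims now follow from (9) and (20). ∎

## Appendix C. Proof of Theorem 3(a), (c), (d) and the lower bounds

We condition on $n\in[I/2,2I]$, which fails with probability $O(1/I)$. If $X$ is a domain, we place it in a torus and apply Stein's extension operator before any Fourier projection. This operator is bounded on $L^\infty$ and on every $H^\sigma$, $\sigma\ge0$.

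Let $S_K$ be a smooth Fourier cutoff, equal to one for $|\omega|\le K/2$ and zero for $|\omega|\ge K$. It is uniformly bounded on $L^\infty$, and for $0\le\sigma\le a$,

$$\|\varphi-S_K\varphi\|_0+K^{-a}\|S_K\varphi\|_a\lesssim K^{-\sigma}\|\varphi\|_\sigma.\tag{22}$$

By (F1), $u^*=\log f^*$ is bounded in $H^\beta\cap L^\infty$. We take $L$ to be a large constant.

**Part (a).** Let $K\asymp T^{1/2a}$. We use only $K^{2\beta+2a+d}\lesssim n$, so the argument also applies to any fixed multiple of $T_\beta$.

By the open mapping theorem, each $\varphi\in H^a$ equals $A^*w$ for some $w$ with $\|w\|\lesssim\|\varphi\|_a$. Apply this to $S_Ku^*$ and $S_Kq$. By (22), the first two terms of (9) are $O(K^{-2\beta})$. So are the last two.

For the noise, let $\ell$ be a continuous linear functional on $H^s$. Then

$$n\,\mathbb E|\ell(\xi)|^2\le\mathbb E|\ell(\kappa_Y)|^2=\sup_{\|w\|_{L^2(P)}\le1}|\ell(A^*w)|^2\lesssim\|\ell\|_{(H^a)'}^2.\tag{23}$$

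In particular, $\mathbb E|\hat\xi(\omega)|^2\lesssim n^{-1}(1+|\omega|)^{-2a}$. Summing over frequencies,

$$\mathbb E\Big[T\|S_K\xi\|_a^2+T^2\|\xi-S_K\xi\|_0^2\Big]\lesssim K^{2a+d}/n\lesssim K^{-2\beta}.\tag{24}$$

It remains to check the constraint in $\mathcal E_T$. For $J=K,2K,4K,\dots$, let $\xi_J=(S_{2J}-S_J)\xi$. By (23), $\xi_J(x)$ has variance $O(J^{d-2a}/n)$. By (3), it is an average of terms bounded by $CJ^{d/2-s}$. Combining (F2) with Nikolskii's inequality $\|\xi_J\|_\infty\lesssim J^{d/p}\|\xi_J\|_{L^p}$ gives

$$\big(\mathbb E\|\xi_J\|_\infty^p\big)^{1/p}\lesssim J^{d/p}\big(J^{d/2-a}n^{-1/2}+J^{d/2-s}n^{-1}\big).$$

For a large fixed $p$, summing over $J$ bounds the $L^p$ norm of the random variable $T\|\xi-S_K\xi\|_\infty$ by $CK^{d/p-\beta}$. So the constraint fails with probability $O(K^{d-p\beta})=O(K^{-2\beta})$. Theorem 2 gives $\mathcal R(T)\lesssim K^{-2\beta}$.

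**Part (c).** Let $l=N^{1/d}$ and $s=\beta$, and take $K\asymp T^{1/2a}$ with $K<l/2$. The binned response is $\bar k(y-x)$ for $y$ on a grid, where $\bar k$ is the average of $k$ over a cube of side $1/l$.

The constants of Theorem 2 are uniform in $N$. Indeed, (3) is uniform, and the cells of Appendix A can be taken to be blocks of adjacent detectors of a fixed approximate size. The binned backprojection $A_N^*$ is $A^*$ restricted to step functions, so all the noise bounds of part (a) remain valid.

The Fourier coefficients of $\bar k$ are no larger than those of $k$ in modulus, and comparable to them for $|\omega|<l/2$. Given $\varphi$ with frequencies at most $K$, solve the convolution equation for $\bar k$ exactly and sample the solution on the grid. The resulting $w$ has $\|w\|\lesssim\|\varphi\|_a$. The error $A_N^*w-\varphi$ consists of the aliases at $\omega+lj$, $j\ne0$, so

$$\|A_N^*w-\varphi\|_\sigma\lesssim l^{\sigma-a}\|\varphi\|_a\qquad(0\le\sigma<a-d/2).$$

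Apply this to $S_Ku^*$, $S_Kq$ and $TS_K\xi$. Their $H^a$ norms are $O(K^{a-\beta})$; for the last, this holds in every fixed moment by (24) and (F2).

The additional errors are therefore $O(K^{-\beta})$ in $L^2$. Choosing $d/2<\sigma<\beta$ shows that they are $O(K^{\sigma-\beta})$ in $L^\infty$. The proof of (a) again gives $\mathcal R(T)\lesssim K^{-2\beta}\asymp r_\beta+N^{-2\beta/d}$.

**Part (d).** Here (3) holds for every $s$, and we take $s>\max(\beta,d/2)$. Let $K=(\delta\log T)^{1/\gamma}$ with $\delta$ small. Then $S_K\varphi=A^*w$ with $\|w\|^2\lesssim T^{1/2}\|\varphi\|_0^2$. The first two terms of (9) are $O(K^{-2\beta}+T^{-1/2})$. The third is $O(T^2/n)$, by taking $w=0$. This gives the upper bound.

**Lower bounds.** Let $\phi=\partial_1^{\lceil a\rceil}\phi_0$ for a nonzero smooth bump $\phi_0$. Place $J\asymp K^d$ disjoint translates $\phi_j$ of $\phi(K\cdot)$ in $X$, and set

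$$f_e=1+\delta K^{-\beta}\sum_je_j\phi_j,\qquad e\in[-1,1]^J.$$

For small $\delta$, these functions lie in $\mathcal F_\beta$. Integration by parts and interpolation give $|\langle f_e-1,\varphi\rangle|\lesssim\delta K^{-\beta-a}\|\varphi\|_a$. Hence $\|A(f_e-1)\|\lesssim\delta K^{-\beta-a}$.

Take $K\asymp I^{1/(2\beta+2a+d)}$. The Kullback–Leibler divergence from the data law under $f_e$ to that under $1$ is at most $I\|A(f_e-1)\|^2\lesssim\delta^2J$. The Varshamov–Gilbert bound supplies $e^{\Omega(J)}$ sign vectors with pairwise $R(f_e,f_{e'})\gtrsim\delta^2K^{-2\beta}$. Fano's inequality, with $\delta$ small, gives $\mathcal R_{\min}\gtrsim r_\beta$ for every $\beta>0$.

For any system with $N$ detectors, take instead $2N\le J\lesssim N$. An extreme point $e$ of $\{e\in[-1,1]^J:A(f_e-1)=0\}$ has at least $J-N$ coordinates equal to $\pm1$. The images $f_e$ and $1$ have the same data law, so $\mathcal R_{\min}\gtrsim N^{-2\beta/d}$.

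In case (d), compare $1$ with $1+\delta K^{-\beta}\cos(2\pi Kx_1)$, where $K=\lceil(C\log I)^{1/\gamma}\rceil$. For large $C$, the divergence between the data laws tends to zero. Thus $\mathcal R_{\min}\gtrsim K^{-2\beta}$. ∎

## Appendix D. Proof of Theorem 3(b)

The system has order $a$ and satisfies (3) for all $s\in(d/2,a-d/2)$. Part (a) therefore covers $\beta<a-d/2$. For larger $\beta$, fix

$$d/2<\rho<s<a-d/2\le\beta,\qquad\eta=(s-\rho)/2a.$$

We first show that the noiseless iterates converge in $H^\rho$, and then linearize around $f^*$. Put $v_t=f_t/f^*-1$. Bars denote noiseless quantities.

**Step 1: global convergence in $H^\rho$.** Let $K=t^{1/2a}$ and $e=\log\bar f_t-u^*$. By (20) and (22), for large $t$,

$$e=A^*\bar w_t+(\bar q_t-u^*),\qquad\|\bar w_t\|\lesssim K^{a-s},\qquad\|\bar q_t-u^*\|_s\lesssim1,$$

and $\int\min(e^2,|e|)\,d\mu\lesssim D(f^*\|\bar f_t)\lesssim K^{-2s}$.

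By the displayed decomposition, the frequencies of $e$ above $K$ contribute $O(K^{\rho-s})$ to $\|e\|_\rho$. For the lower frequencies, split $e$ according to whether $|e|\le1$. This gives an $L^2$ part and an $L^1$ part, which together contribute at most

$$CK^\rho\big(K^{-s}+K^{d/2}K^{-2s}\big)\lesssim K^{\rho-s}.$$

Exponentiating by (F1), and using (6) and (7) for bounded $t$, we obtain

$$\|\bar v_t\|_\rho\lesssim t^{-\eta}\qquad(t\ge1).\tag{25}$$

**Step 2: the linearized operator.** Let $Bv=A(f^*v)/Af^*$ and $Q=A^*B$, so that $b_t=Bv_t$. Use a star for the norm and inner product of $L^2(f^*\mu)$. In that space $Q$ is self-adjoint, with $\langle v,Qv\rangle_*=P(Bv)^2$. By Cauchy–Schwarz, $0\preceq Q\preceq1$.

The functions $(f^*)^{\pm1}$ are bounded in $H^\beta$, and $(Af^*)^{\pm1}$ are bounded in $H^{\beta+a}$. So $Q:H^\sigma\to H^{\sigma+2a}$ is an isomorphism for $0\le\sigma\le\beta$. In particular, its eigenvalues satisfy $\lambda_j\asymp j^{-2a/d}$. Iterating this isomorphism and interpolating gives the first of the estimates

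$$\|v\|_\sigma\asymp\|Q^{-\sigma/2a}v\|_*,\qquad\|Bv\|_\sigma\lesssim\|Q^{1/2}v\|_\sigma\qquad(0\le\sigma\le\max(\beta,a)).$$

The second holds at $\sigma=0$ by the formula for $\langle v,Qv\rangle_*$. For $\sigma\ge a$ it follows from $\|Bv\|_\sigma\lesssim\|v\|_{\sigma-a}$. Interpolation covers the values in between.

For $t\ge1$ and $0\le\sigma\le\beta$, define $[v]_{\sigma,t}=\|Q^{-\sigma/2a}(1+tQ)v\|_*$. The spectral theorem gives

$$\|v\|_\sigma+\sqrt t\,\|Bv\|_\sigma+t\|Qv\|_\sigma\lesssim[v]_{\sigma,t},\tag{26}$$

$$[(1-Q)^{t-1-r}\varphi]_{\sigma,t}\lesssim\frac t{t-r}\|\varphi\|_\sigma\qquad(0\le r<t),\tag{27}$$

$$[(1-Q)^{t-1-r}\varphi]_{0,t}\lesssim t^{-\beta/2a}\|\varphi\|_\beta\qquad(0\le r\le t/2).\tag{28}$$

Write $\Gamma(t,r)=\frac t{t-r}r^{-1-\eta}$. We solve recursions with this kernel by Lemma 1 of Appendix F.

**Step 3: the bias.** The noiseless recursion is

$$\bar v_{t+1}=(1-Q)\bar v_t+F_t,\qquad F_t=-\bar v_t\,Q\bar v_t+(1+\bar v_t)A^*\chi(\bar b_t).$$

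Note that $\|Bv\|_\rho^2\lesssim\|v\|_\rho\|Qv\|_\rho$. Using this together with (F1), (12), (25) and (26), we get

$$\|F_t\|_\rho\lesssim t^{-1-\eta}[\bar v_t]_{\rho,t},\qquad\|F_t\|_\sigma\lesssim t^{-1}[\bar v_t]_{\rho,t}[\bar v_t]_{\sigma,t}\quad(0\le\sigma\le\beta).\tag{29}$$

Unrolling the recursion from time $\lceil t/2\rceil$ gives

$$[\bar v_t]_{\rho,t}\lesssim t^{-\eta}+\sum_{t/2\le r<t}\Gamma(t,r)[\bar v_r]_{\rho,r}.$$

Lemma 1, applied to $t^\eta[\bar v_t]_{\rho,t}$, shows that $[\bar v_t]_{\rho,t}\lesssim t^{-\eta}$. So (29) becomes $\|F_t\|_\sigma\lesssim t^{-1-\eta}[\bar v_t]_{\sigma,t}$ for all $\sigma\le\beta$.

Next unroll from time one, where $\bar v_1=A^*Af^*/f^*-1$ is bounded in $H^\beta$. By (27) and Lemma 1, $[\bar v_t]_{\beta,t}\lesssim1$. Consequently $\sum_r\|F_r\|_\beta\lesssim1$.

Finally, use (28) for the initial term and for $r\le t/2$, and (27) for the remaining terms:

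$$[\bar v_t]_{0,t}\lesssim t^{-\beta/2a}+\sum_{t/2<r<t}\Gamma(t,r)[\bar v_r]_{0,r}.$$

Apply Lemma 1 to $t^{\beta/2a}[\bar v_t]_{0,t}$. Altogether, we have proved

$$[\bar v_t]_{\rho,t}\lesssim t^{-\eta},\qquad\|\bar v_t\|_\beta\lesssim1,\qquad[\bar v_t]_{0,t}\lesssim t^{-\beta/2a}.\tag{30}$$

**Step 4: the linear noise.** Now take $T\asymp T_\beta$ and $K=T^{1/2a}$. Regard $G=A_n^*-A^*$ as an operator on $H^\rho$. It is a centered average of the rank-one maps $\varphi\mapsto\varphi(Y_i)\kappa_{Y_i}$, whose Hilbert–Schmidt norms are bounded. By (F2), $\|G\|=O(n^{-1/2})$ in every fixed moment.

Let $z_t^0=\sum_{r<t}(1-Q)^r\xi$ and $\vartheta(\lambda)=\min\{T,\sqrt{T/\lambda}\}$. For $\sigma\in\{0,\rho\}$, put

$$\pi_\sigma=\|Q^{-\sigma/2a}\vartheta(Q)\xi\|_*+\sqrt T\,\|G\|.$$

By the spectral theorem, for $1\le t\le T$,

$$\|z_t^0\|_\sigma+\sqrt t\,\|Bz_t^0\|_\sigma+t\|\xi-Qz_t^0\|_\sigma\lesssim\pi_\sigma.\tag{31}$$

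The covariance of $\xi$ in $L^2(f^*\mu)$ is at most $Q/n$. Since $\sigma<a-d/2$,

$$\mathbb E\,\pi_\sigma^2\lesssim\frac1n\sum_j\lambda_j^{-\sigma/a}\min\{T^2\lambda_j,T\}+\frac Tn\lesssim\frac{K^{2a+2\sigma+d}}n\asymp K^{2\sigma-2\beta}.\tag{32}$$

The first term of $\pi_\rho$ is the norm of an average of vectors of size $O(T)$. So (F2) gives $\pi_\rho=O(K^{\rho-\beta})$ in every fixed moment. As $T^{-\eta}=K^{\rho-s}$ and $s<\beta$, for each fixed $\delta'>0$,

$$\mathbb P\big(\pi_\rho>\delta'T^{-\eta}\big)\lesssim K^{-2\beta}.\tag{33}$$

**Step 5: the nonlinear noise.** Write $v_t-\bar v_t=z_t=z_t^0+z_t^1$. Subtracting the two recursions gives $z_{t+1}^1=(1-Q)z_t^1+E_t$, where

$$E_t=z_t\bar h_t+v_t(\xi-Qz_t)+(1+v_t)\Big\{A^*\big[\chi(b_t)-\chi(\bar b_t)\big]-G\frac{b_t}{1+b_t}\Big\}$$

and $\bar h_t=-Q\bar v_t+A^*\chi(\bar b_t)$. Since $z_0=0$ and $\xi=G1$, we have $\|z_1^1\|_\rho\lesssim\|G\|$.

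Let $x_{\sigma,t}=\pi_\sigma+[z_t^1]_{\sigma,t}$, and fix $t\le T$. Suppose inductively that $x_{\rho,r}\le\delta r^{-\eta}$ for $1\le r<t$. Here $\delta$ is a constant small enough to keep $1+b_r$ bounded below, given (12) for $\bar b_r$. Then (26), (30) and (31) imply

$$\|v_r\|_\rho\lesssim r^{-\eta},\qquad\|b_r\|_\rho+\|\bar b_r\|_\rho\lesssim r^{-1/2-\eta},\qquad\|\bar h_r\|_\rho\lesssim r^{-1-\eta}.$$

Elements of $H^\rho$ act as multipliers on both $H^0$ and $H^\rho$, and

$$\chi(b)-\chi(\bar b)=(b-\bar b)\,\frac{b+\bar b+b\bar b}{(1+b)(1+\bar b)}.$$

Each term of $E_r$ therefore has $H^\sigma$ norm $O(r^{-1-\eta}x_{\sigma,r})$, for $\sigma\in\{0,\rho\}$. By (27),

$$x_{\sigma,t}\lesssim\pi_\sigma+\sum_{1\le r<t}\Gamma(t,r)x_{\sigma,r}.$$

Lemma 1 gives $x_{\sigma,t}\le C_1\pi_\sigma$. Outside the event in (33), with $\delta'=\delta/C_1$, this closes the induction. Hence

$$\|z_t\|_0+\sqrt t\,\|Bz_t\|_0\lesssim\pi_0\qquad(1\le t\le T).\tag{34}$$

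Since $R(f^*,f_T)\le\|v_T\|_*^2$, combining (30) and (32)–(34) gives $\mathbb E\,R(f^*,f_T)\lesssim K^{-2\beta}\asymp r_\beta$. ∎

## Appendix E. Proof of Theorem 4

Let $\delta_t=\|Af_t-Af^*\|^2$, and let $T$ be any fixed multiple of $T_\beta$. We claim that, with probability tending to one, there is a variable $\varepsilon'=O_{\mathbb P}(r_\beta)$ such that

$$\min_{1\le t\le T}\delta_t\lesssim\varepsilon'/T,\qquad R(f^*,f_t)\lesssim\varepsilon'+T\delta_t\quad(1\le t\le T).\tag{35}$$

In case (a), $b_t(y)=\langle\kappa_y,\varphi_t\rangle_{H^s}$ for some $\varphi_t$ with $\|\varphi_t\|_s\lesssim\|f_t-f^*\|_{L^1}\le2$. By (13), $|b_t|_n^2$ and $\delta_t$ are comparable up to an additive $O(\log n/n)$. So (21) gives (35), with $\varepsilon'=\varepsilon+T\log n/n$.

In the setting of Appendix D, split the spectrum of $Q$ at $1/T$. The upper part of $v_t$ has squared norm $O(T\delta_t)$. By (30) and (34), the lower part has squared norm $O(T^{-\beta/a}+\pi_0^2)$, and $T\delta_T$ obeys the same bound. This again gives (35).

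Now condition on the first group of photons. The functions $Af_t-Af^*$ are bounded and have variance $O(\delta_t)$ under $P$. By Bernstein's inequality and a union bound, with probability $1-O(1/I)$,

$$2\big|(P'-P)(Af_t-Af^*)\big|\le\tfrac12\delta_t+C\log I/I\qquad(1\le t\le I).$$

The definition of $\hat T$ and the first part of (35) then give

$$\delta_{\hat T}+\frac{\hat T^{d/2a}}I\lesssim\min_{1\le t\le I}\Big\{\delta_t+\frac{t^{d/2a}}I\Big\}+\frac{\log I}I=O_{\mathbb P}\Big(\frac{r_\beta}{T_\beta}\Big),$$

because $T_\beta^{d/2a}/I\asymp r_\beta/T_\beta$. Thus $\hat T=O_{\mathbb P}(T_\beta)$ and $T_\beta\delta_{\hat T}=O_{\mathbb P}(r_\beta)$. The second part of (35), with a sufficiently large fixed multiple of $T_\beta$, completes the proof. ∎

## Appendix F. Auxiliary results

**(F1) Sobolev calculus** [22, Ch. 2]. For $\sigma\ge0$,

$$\|\varphi\psi\|_\sigma\lesssim\|\varphi\|_\infty\|\psi\|_\sigma+\|\varphi\|_\sigma\|\psi\|_\infty.$$

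If $g(0)=0$ and $g$ is smooth near a fixed compact interval containing $0$ and the range of $\varphi$, then $\|g(\varphi)\|_\sigma\lesssim\|\varphi\|_\sigma$. For $\rho>d/2$, the space $H^\rho$ embeds compactly in $C(X)$, and $\|\varphi\psi\|_\sigma\lesssim\|\varphi\|_\rho\|\psi\|_\sigma$ for $0\le\sigma\le\rho$.

**(F2) Moments** [23, Ch. 6]. Let $\bar Z$ be the average of $n$ independent centered Hilbert-space vectors of norm at most $U$. For $p\ge2$,

$$(\mathbb E\|\bar Z\|^p)^{1/p}\le C_p\big[(\mathbb E\|\bar Z\|^2)^{1/2}+U/n\big].$$

**(F3) Matrix Bernstein inequality** [24]. Let $\bar Z$ be the average of $n$ i.i.d. centered symmetric matrices with $\|Z\|\le U$, $\|\mathbb EZ^2\|\le U$ and $\operatorname{tr}\mathbb EZ^2\le U^2$. For $u>0$,

$$\mathbb P\Big(\lambda_{\max}(\bar Z)>\sqrt{2Uu/n}+Uu/(3n)\Big)\le\frac{Uu}{e^u-u-1}.$$

**Lemma 1.** *Let $\eta>0$. Suppose a finite or infinite nonnegative sequence satisfies*

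$$x_t\le\alpha+C_0\sum_{1\le r<t}\frac t{t-r}\,r^{-1-\eta}x_r\qquad(t\ge1).$$

*Then $x_t\le C\alpha$, where $C$ depends only on $C_0$ and $\eta$.*

*Proof.* Splitting the sum at $t/2$ shows that, for $t>r_0$, the kernel summed over $r_0\le r<t$ is $O(r_0^{-\eta}+t^{-\eta}\log 2t)$. Choose $r_0$ so that this is at most $1/(2C_0)$.

Since $t/(t-r)\le r+1$, finite induction gives $x_r\lesssim\alpha$ for $r<r_0$, and these terms contribute $O(\alpha)$ to every later sum. Hence $x_t\le C'\alpha+\frac12\max_{r<t}x_r$, and the claim follows by induction. ∎
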